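# Non-Gaussian density fluctuations in particle systems with short-range forces via the Dean–Kawasaki equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Dean–Kawasaki equation is known to describe density fluctuations beyond Gaussian order when each particle feels a diverging number of others. We treat the regime for which fluctuating hydrodynamics was proposed, where the range of the forces is the distance between neighbouring particles. We consider weak, bounded, finite-range forces obeying the law of action and reaction, in any dimension and far from equilibrium. We prove that the rescaled cumulants of the density converge to those predicted by the Dean–Kawasaki equation with an effective pressure tensor, and that the fluctuations have an Edgeworth expansion. Any order is reached once the coupling is below a threshold that depends on the order but not on the number of particles. The forces need not derive from a potential, and no invariant measure is used.

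## 1. Introduction

According to *fluctuating hydrodynamics* [Sp91], the density of $N$ Brownian particles with short-range forces obeys an equation of Dean–Kawasaki type [De, Ka],
$$\partial_t\rho=\nabla^2:P(\rho)+N^{-1/2}\,\nabla\cdot(\sqrt{2\rho}\,\xi).\tag{1.1}$$
Here $\xi$ is space-time white noise, $P(\rho)$ is a symmetric pressure tensor, and $\nabla^2:P=\sum_{a,b}\partial_a\partial_bP_{ab}$. We study this claim for the system
$$dx_i=\lambda L\;b\Big(Lx_i,\sum_{j\ne i}\delta_{Lx_j}\Big)dt+\sqrt2\,dB_i,\qquad L=N^{1/d},\tag{1.2}$$
on $\mathbb T=\mathbb R^d/\mathbb Z^d$, with empirical measure $\mu_t=N^{-1}\sum_i\delta_{x_i(t)}$. The force $b$ has range one, and the coupling $\lambda$ is independent of $N$.

Cornalba, Fischer, Ingmanns and Raithel [CFIR] justified the Dean–Kawasaki equation to arbitrary order for interaction radii $r_I$ that are at least a negative power of $\log N$. They name the local limit $r_I\to0$ as a goal. For pair forces, (1.2) is the one-species form of their system at $r_I=N^{-1/d}$. A particle now has $O(1)$ neighbours, so the forces do not average to a mean field, and $P$ is determined by microscopic correlations.

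Equation (1.1) is too singular to be solved as written, but it makes a definite prediction. Let $\mathcal O$ be linear in the density, and write $\mathbb E[e^{Nz\mathcal O}\mid\rho_t=\rho]=e^{NU(t,\rho;z)}$. At leading order in $N$, a formal use of Itô's formula gives the Hamilton–Jacobi equation of macroscopic fluctuation theory [BDGJL],
$$\partial_tU+\int h\,\nabla^2:P(\rho)+\int\rho\,|\nabla h|^2=0,\qquad h=\frac{\delta U}{\delta\rho}.\tag{1.3}$$
So the $n$-th cumulant of $\mathcal O$ should be asymptotic to $N^{1-n}\partial_z^nU|_{z=0}$. The orders $n=1,2$ are the hydrodynamic limit and the Gaussian theory. The nonlinear structure of the fluctuations is tested only by $n\ge3$.

**Main Result** (informal version of Theorem 2.1). *Suppose that the forces have finite range, sum to zero, and change by a bounded total amount when particles are added. Fix $m$. If $|\lambda|\le\lambda_0(m)$, there is a pressure tensor $P$ such that, in every dimension and for every smooth bounded initial profile,*
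$$\mathrm{Cum}_n(\mathcal O)=N^{1-n}\big(\partial_z^nU|_{z=0}+O(N^{-\alpha})\big),\qquad n\le m.$$
*The law of $N^{1/2}(\mathcal O-\mathbb E\mathcal O)$ has an Edgeworth expansion with error $O(N^{-(m-1)/2})$.*

Three features deserve mention.

- The non-Gaussian predictions of (1.1) are confirmed at the physical interaction range, for systems with no exact solvability or monotonicity.
- The dynamics may be irreversible, with unknown invariant measures. The existence of $P$ is part of the result.
- The initial state is a single configuration, and the profile may contain vacuum.

The result also has limits. The threshold $\lambda_0$ depends on $m$, and there is one species. Pair forces must be switched off in very dense clusters (Example 3.1). Finally, (1.1) enters through (1.3), and not through a discretised SPDE.

### 1.1. Related literature

**1.1.1. The Dean–Kawasaki model.** The unregularised equation with the bare interaction is solved only by empirical measures [KLR]. Regularised versions approximate independent particles [CF, DKP, DDP] and mean-field particles [CFIR, DJP] beyond Gaussian order. In the moderate regime $Nr_I^d\to\infty$, central limit theorems are known under restrictions on $r_I$ [Oe, Hu]. A law of large numbers in the whole of that regime is proved in [KP].

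**1.1.2. Short-range systems.** For Brownian particles at the scale (1.2), Spohn [Sp86] proved Gaussian fluctuations in equilibrium. Varadhan [Va] proved the hydrodynamic limit for $d=1$; see also [BL]. Quantitative equilibrium results for a related continuum model are in [GMN].

Away from equilibrium, Gaussian limits are known for lattice models with product reference measures, in one dimension [CY] and for $d\le3$ [JM, LS]. Refined Gaussian approximations of the simple exclusion process are given in [GK]. Higher cumulants are classical for exactly solvable lattice gases [Der]. We know of no published result on them for systems such as (1.2).

**1.1.3. Ideas used.** Iterated add-one differences appear in [GGMN], and Glauber derivatives bound mean-field cumulants in [Du]. Expansions through derivatives of the mean-field flow are developed in [CST]. The recursion (5.5) is a form of the martingale cumulant recursion of [FGR]. We perturb the Laplacian in the manner of Cordes [Co], and choose weights in the manner of Rubio de Francia [RdF]. Section 7 follows the consistency–stability scheme; compare [MM]. The new ingredient is the closed estimate of Section 5.

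## 2. Main Result

Fix times $0<t_1<\dots<t_{j_*}=T$ and functions $f_j\in C^\infty(\mathbb T)$, and put
$$\mathcal O=\sum_j\langle f_j,\mu_{t_j}\rangle .$$
Joint cumulants of several such observables follow by polarisation. Let $\Phi_t$ be the solution map of
$$\partial_t\rho=\nabla^2:P(\rho).\tag{2.1}$$
Writing $\rho_{t'}=\Phi_{t'-t}\rho$, the Taylor coefficients of (1.3) are
$$U^{(1)}(t,\rho)=\sum_{t_j>t}\int f_j\,\rho_{t_j},\tag{2.2}$$
$$U^{(n)}(t,\rho)=\sum_{k=1}^{n-1}\binom nk\int_t^T\!\!\int\rho_{t'}\,\nabla h^{(k)}(t',\rho_{t'})\cdot\nabla h^{(n-k)}(t',\rho_{t'})\,dx\,dt'.\tag{2.3}$$
Here $h^{(k)}=\delta U^{(k)}/\delta\rho$ is defined by $\frac d{d\epsilon}\big|_{0+}U^{(k)}(t,\rho+\epsilon\psi)=\int h^{(k)}\psi$ for smooth $\psi\ge0$.

**Theorem 2.1** (Nonlinear fluctuating hydrodynamics at short range). *Let $d\ge1$, $m\ge2$ and $M\ge1$, and let $b$ satisfy Assumptions A1–A3 below. There are $\lambda_0(d,m,M,b)>0$ and $\alpha(d,m)>0$ such that the following holds for $|\lambda|\le\lambda_0$.*

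*(i) There is $P\in C^{m+5}([0,M+1];\mathbb R^{d\times d}_{\rm sym})$, determined by $\lambda$ and $b$, with $\frac12I\le P'\le2I$. For this $P$, the functionals (2.2)–(2.3) are well defined for $n\le m$.*

*(ii) For initial data satisfying Assumption A4, the numbers $\gamma_n=N^{n-1}\mathrm{Cum}_n(\mathcal O)$ obey*
$$|\gamma_n-U^{(n)}(0,\rho_0)|\le CN^{-\alpha},\qquad 1\le n\le m .$$

*(iii) Let $Y=N^{1/2}(\mathcal O-\mathbb E\mathcal O)$ and $\mathsf E_m(v)=\sum_{l\le m}v^l/l!$. Then, for all $\xi\in\mathbb R$,*
$$\Big|\mathbb Ee^{i\xi Y}-e^{-\gamma_2\xi^2/2}\,\mathsf E_m\Big(\sum_{n=3}^m\frac{(i\xi)^n\gamma_n}{n!\,N^{n/2-1}}\Big)\Big|\le C(1+|\xi|)^CN^{-(m-1)/2}.$$

*The constant $C$ is independent of $N$ and $\xi$.*

**Remark 2.2.** The case $m=2$ gives the hydrodynamic limit and the non-equilibrium central limit theorem. For $m=3$, write $U_n=U^{(n)}(0,\rho_0)$ and suppose $U_2>0$. Fourier inversion gives, for Schwartz functions $g$ and a standard Gaussian $G$,
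$$\mathbb Eg\Big(\frac Y{\sqrt{\operatorname{Var}Y}}\Big)=\mathbb Eg(G)+\frac{U_3}{6U_2^{3/2}\sqrt N}\,\mathbb Eg'''(G)+O(N^{-1/2-\alpha}).$$
Thus (1.1) predicts the first deviation from Gaussianity correctly.

**Remark 2.3.** Let $\mathcal O=\langle f,\mu_T\rangle$. Solve $\partial_th+P'(\rho):\nabla^2h=0$ with $h_T=f$, and $\partial_t\psi=\nabla^2:(P'(\rho)\psi)-2\nabla\cdot(\rho\nabla h)$ with $\psi_0=0$. Then (2.3) reads
$$U_2=2\iint\rho|\nabla h|^2,\qquad U_3=\iint\big(6\psi|\nabla h|^2+3\psi^2P''(\rho):\nabla^2h\big).$$
The two terms of $U_3$ come from the multiplicative noise and from the nonlinear pressure.

### 2.1. Structure of the paper

Section 3 fixes the setting and Section 4 outlines the argument. Section 5 contains the key estimate. Section 6 proves the theorem, using the hydrodynamic limit of Section 7 and the moment bound of Section 8. Section 8 relies only on Proposition 5.2, and Section 7 only on Sections 5.2 and 8. Appendix A proves a weighted parabolic estimate, and Appendix B checks the examples.

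## 3. Setting, Notation, and Assumptions

### 3.1. The particle system in microscopic variables

To simplify indices, let $L$ be a large integer. Put $\mathbb T_L=\mathbb R^d/L\mathbb Z^d$, $X_i(s)=Lx_i(s/L^2)$ and $\eta_s=\sum_i\delta_{X_i(s)}$. The letters $s,\tau$ denote microscopic times, and $t$ denotes macroscopic time.

An *observable* is a function of finite configurations $\eta$ that is smooth in the positions for each particle number. The generator is
$$\mathcal Lu(\eta)=\sum_{y\in\eta}\big(\Delta_y+\lambda b(y,\eta-\delta_y)\cdot\nabla_y\big)u(\eta),$$
and $\mathcal T_s$ is its semigroup. For a profile $\rho\ge0$ on $\mathbb T$, the symbol $\mathbb E_\rho$ means that the initial configuration is Poisson with intensity $\rho(x/L)\,dx$. For lattice points $z$, set $Q_z=z+[0,1)^d$ and
$$\Lambda(\eta)=1+\max_z\eta(Q_z).$$

For measures on $\mathbb T_L$, let $\|\nu\|_\ell=\sup\{\nu(g):|g|\le1,\ |\nabla g|\le1/\ell\}$. The same norm on $\mathbb T$ with $\ell=1$ is written $\|\cdot\|_{BL}$. Thus $\|\mu-\mu'\|_{BL}=N^{-1}\|\eta-\eta'\|_L$ for the rescaled measures $\mu,\mu'$ of $\eta,\eta'$. We fix an even smooth probability density $\chi$ supported in the unit ball, and put $\chi_\ell=\ell^{-d}\chi(\cdot/\ell)$.

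### 3.2. Differences and function spaces

Let $D_xu(\eta)=u(\eta+\delta_x)-u(\eta)$. For $\mathbf x=(x_1,\dots,x_k)$ and $A\subset[k]=\{1,\dots,k\}$, put $D_A=\prod_{a\in A}D_{x_a}$. We regard $D^ku=D_{[k]}u$ as a function of $\mathbf x$, and call the $x_a$ *ghosts*. A plain $\nabla$ acts on ghost variables, while $\nabla_y$ moves the particle $y\in\eta$. Note that
$$\nabla_yu(\eta)=\nabla_xD_xu(\eta-\delta_y)\big|_{x=y}.\tag{3.1}$$

For an integer $r>d/2$ and $Q_{\mathbf z}=Q_{z_1}\times\dots\times Q_{z_k}$, define
$$|\phi|_{r,\mathbf z}^2=\sum_{|\nu_1|,\dots,|\nu_k|\le r}\int_{Q_{\mathbf z}}|\partial_{x_1}^{\nu_1}\cdots\partial_{x_k}^{\nu_k}\phi|^2 .$$
This is the norm of $H^r\otimes\dots\otimes H^r$. Three operations are bounded for it: freezing a variable, identifying two variables, and taking products. The first is the Sobolev embedding. The other two follow, one variable at a time, from the Cauchy–Schwarz inequality in Fourier space and the bound $\langle\cdot\rangle^{-2r}*\langle\cdot\rangle^{-2r}\le C\langle\cdot\rangle^{-2r}$.

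For nonnegative arrays $a(\mathbf z)$, let
$$\|a\|_1=\sum_{\mathbf z}a(\mathbf z),\qquad\|a\|_{\infty,1}=\max_j\max_{z_j}\sum_{(z_i)_{i\ne j}}a(\mathbf z).$$
For an observable $u$, set
$$\|u\|_{K,r,c}=\max_{1\le k\le K}\Big\|\sup_\eta\Lambda(\eta)^{-c}|D^ku(\eta)|_{r,\,\cdot}\Big\|_{\infty,1}.$$
The seminorm $\|\nabla u\|_{K,r,c}$ is defined in the same way, with $\nabla D^ku$ in place of $D^ku$.

**Convention.** We write $A\preceq B$ if, for every $\varsigma>0$, there is $\lambda_0>0$ such that $A\le CL^\varsigma B$ for $|\lambda|\le\lambda_0$. Here $\lambda_0$ depends only on $\varsigma,d,m,M,b$ and the indices of the norms involved. The constant $C$ may also depend on $T$, the $f_j$ and bounds on the profiles, but not on $L$, $\lambda$, time or the configuration. Only finitely many such estimates are used, so $\varsigma$ and $\lambda_0$ can be fixed at the end.

### 3.3. Assumptions

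The vector $b(x,\eta)$ is the force exerted on a particle at $x\in\mathbb R^d$ by the finite configuration $\eta$ of the other particles.

**Assumption A1** (Finite range). The force is translation invariant and smooth in all positions. It depends only on the particles at distance less than one from $x$.

**Assumption A2** (Action and reaction). For all $\eta$, we have $\sum_{y\in\eta}b(y,\eta-\delta_y)=0$.

**Assumption A3** (Bounded response). For every $k\ge1$ and every derivative $\partial^\nu$ in $(x_1,\dots,x_k)$,
$$\sup_{\eta,\mathbf x}\Big(|\partial^\nu D_{[k]\setminus\{1\}}b(x_1,\eta)|+\sum_{y\in\eta}|\partial^\nu D_{[k]}b(y,\eta-\delta_y)|\Big)<\infty .$$

**Assumption A4** (Initial data). The initial configurations are deterministic and satisfy $\Lambda(\eta_0)\le C\log N$ and $\|\mu_0-\rho_0\|_{BL}\le CL^{-1/4}$. Here $\rho_0\in C^{3,1/2}(\mathbb T)$ and $0\le\rho_0\le M$.

Assumption A2 carries over to $\mathbb T_L$, because $D_x$ of the total force is a local quantity. Assumption A3 plays the part of the usual Lipschitz condition on zero-range rates. Typical i.i.d. samples from $\rho_0$ satisfy A4.

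**Example 3.1.** Assumptions A1–A3 hold in the following cases (Appendix B).

(a) Any smooth odd pair force of range $1/4$, switched off smoothly in clusters of more than $n_0$ particles. The number $n_0$ is arbitrary. The force may be anisotropic or transverse.

(b) The Widom–Rowlinson fluid [WR] with smooth spheres, without any cutoff.

### 3.4. Standard facts

For observables of polynomial growth in the particle number, [LP, Chapters 18–19] gives
$$\tfrac d{d\epsilon}\mathbb E_{\rho+\epsilon\psi}G=\int\psi(\tfrac xL)\,\mathbb E_{\rho+\epsilon\psi}D_xG\,dx,\qquad\operatorname{Var}_\rho G\le\int\rho(\tfrac xL)\,\mathbb E_\rho|D_xG|^2dx.\tag{3.2}$$

Call a set of nonnegative profiles *admissible* if it is bounded in $C^{3,1/2}$ and the supremum of their sup norms is below $M+1$. For $P$ as in Theorem 2.1(i), equation (2.1) is a scalar, uniformly parabolic equation in divergence form. It has unique global classical solutions, and $(\Phi_t)_{t\le T}$ maps an admissible set into an admissible set. This follows from the maximum principle and [LSU, Chapters IV–V].

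## 4. Strategy of the proof of Theorem 2.1: an informal view

### 4.1. The induction step

Let $u^{(n)}$ be the $n$-th cumulant of $N\mathcal O$, as a function of the current configuration. It solves the backward equation with a source that is bilinear in the gradients of the lower cumulants. We show that moving one particle by a unit distance changes $u^{(n)}$ by about $L^{-1}$. The source is then of size $L^{-2}$ per particle, which is just integrable over times $L^2$. To repeat this step, we control $k$ simultaneous perturbations, summed over the positions of $k-1$ of them.

### 4.2. Technical challenges

**4.2.1. Stability over times $L^2$.** Gronwall's lemma loses a factor $e^{C\lambda L^2}$. We therefore let an added particle move as a free Brownian motion, and treat all its interactions as a source. By A2, this source involves only differences of gradients at nearby particles. Since the particles are indistinguishable, these differences vanish on the diagonal. The source is thus of *second* order, and parabolic regularity absorbs it.

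**4.2.2. Summability.** The regularity estimate is an $L^2$ estimate, while the iteration needs $\ell^1$ bounds. Muckenhoupt weights convert one into the other at a cost $L^\varsigma$.

**4.2.3. The pressure.** With no Gibbs measure available, we construct $P$ as a long-time limit of the mean stress. The same smoothing estimate shows that this limit exists.

## 5. The key step: regularity of the semigroup in the particle positions

### 5.1. The equation for the ghosts

For $\emptyset\ne B\subset[k]$, let $\mathbf 1_B(\mathbf z)$ be the indicator that every $z_j$ with $j\notin B$ lies within a fixed distance $C$ of some $z_i$ with $i\in B$. In particular $\mathbf 1_{[k]}=1$.

**Lemma 5.1.** *For every observable $u$,*
$$D^k\mathcal Lu=(\mathcal L+\Delta_{\mathbf x})D^ku+\lambda S_ku,\tag{5.1}$$
*where $\mathcal L$ acts on $\eta$ at fixed $\mathbf x$. Put*
$$\Theta_k(\mathbf z)^2=|\nabla^2D^ku|_{r,\mathbf z}^2+\sum_{y\in\eta}|\nabla\nabla_yD^ku|_{r,\mathbf z}^2 .$$
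*Then, uniformly in $\eta$,*
$$|S_ku|_{r,\mathbf z}\le C\sum_{\emptyset\ne B\subset[k]}\mathbf 1_B(\mathbf z)\sum_{|\mathbf z'-\mathbf z_B|\le C}\Theta_{|B|}(\mathbf z').\tag{5.2}$$

*Proof.* **Step 1: The identity.** Put $\eta_A=\eta+\sum_{a\in A}\delta_{x_a}$. Expanding the forces in $\eta_A$ in differences gives
$$(\mathcal Lu)(\eta_A)=\Big(\mathcal L+\Delta_{\mathbf x}+\lambda\sum_{\emptyset\ne J\subset A}\mathcal V_J\Big)[u(\eta_A)],$$
where
$$\mathcal V_J=\sum_{y\in\eta}D_Jb(y,\eta-\delta_y)\cdot\nabla_y+\sum_{a\in J}D_{J\setminus\{a\}}b(x_a,\eta)\cdot\nabla_{x_a}.$$
Insert $u(\eta_A)=\sum_{B\subset A}D_Bu$ and take the alternating sum over $A$. Only pairs with $J\cup B=[k]$ survive. This proves (5.1) with
$$S_ku=\sum_{J\ne\emptyset}\mathcal V_J\Psi_J,\qquad\Psi_J=\sum_{B\supset[k]\setminus J}D_Bu=(D_{[k]\setminus J}u)(\eta_J).$$

**Step 2: The cancellation.** Write $\mathcal V_J=\sum_{p\in\eta_J}v_p\cdot\nabla_p$ and fix $a\in J$. The sum $\sum_pv_p$ is $D_J$ of the total force, so it vanishes by A2. Hence
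$$\mathcal V_J\Psi_J=\sum_pv_p\cdot G_p,\qquad G_p=(\nabla_p-\nabla_{x_a})\Psi_J .$$
By A1, $v_p=0$ unless $p$ and all $x_j$ with $j\in J$ lie within distance $2$ of $x_a$.

The function $\Psi_J$ is symmetric in the particles of $\eta_J$, so $G_p=0$ when $x_a=p$. Let $\bar G_p$ be the average of $G_p$ in $x_a$ over a cube of bounded size that contains $Q_{z_a}$ and all relevant positions of $p$. Then
$$G_p=(G_p-\bar G_p)-(G_p-\bar G_p)\big|_{x_a=p}.$$
By Poincaré's inequality and the bounded operations of Section 3.2, the norm of $G_p$ is controlled by that of $\nabla_{x_a}G_p$ on the enlarged cube. Moreover,
$$\nabla_{x_a}G_p=\sum_{B\supset([k]\setminus J)\cup\{a\}}(\nabla_{x_a}\nabla_p-\nabla_{x_a}^2)D_Bu .$$
Every term here is bounded by $\Theta_{|B|}$, and every ghost outside $B$ is close to $x_a$.

Finally, A3 and the Sobolev embedding give $\sum_p\|v_p\|_{C^{rk}(Q_{\mathbf z})}\le C$. Summing over $p$ and $J$ proves (5.2). $\square$

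### 5.2. The smoothing estimate

For $\tau\ge0$, put $R=(1+\tau)^{1/2}$ and
$$\Gamma_k(\mathbf z)=(1+|\mathbf z|)^{-dk+\kappa}e^{-\delta|\mathbf z|/R},\qquad\text{so that}\quad\|\Gamma_k\|_1\le CR^\kappa .$$

**Proposition 5.2.** *Let $K\ge1$, $r>d/2$ and $\kappa\in(0,1)$. There are $\lambda_0,\delta,C>0$, independent of $L$ and $\tau$, with the following property. Suppose that $|\lambda|\le\lambda_0$ and that, for some $c\ge0$,*
$$|D^kW|_{r+1,\mathbf z}\le a_k(\mathbf z)\,\Lambda^c\qquad(k\le K).$$
*Then there are arrays $\tilde a_k$, independent of $\eta$, such that*
$$|D^k\mathcal T_\tau W|_{r,\mathbf z}+R\,|\nabla D^k\mathcal T_\tau W|_{r,\mathbf z}\le\tilde a_k(\mathbf z)\,(\mathcal T_\tau\Lambda^{2c})^{1/2}.$$
*We may take $\tilde a_1=CR^\kappa\,\Gamma_1*a_1$. For both $\|\cdot\|_1$ and $\|\cdot\|_{\infty,1}$,*
$$\|\tilde a_k\|\le CR^{(k+1)\kappa}\max_{j\le k}\|a_j\|.$$

*Proof.* Start the process from $\eta$. Put $u_s=\mathcal T_{\tau-s}W$ and
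$$\phi_s=D^ku_s(\eta_s),\qquad Z^i_s=\nabla_{X_i}D^ku_s(\eta_s).$$
By (5.1) and Itô's formula,
$$d\phi=-(\Delta_{\mathbf x}\phi+\lambda S_ku)\,ds+\sqrt2\sum_iZ^i\cdot dB_i .$$
For fixed $\eta$, all these quantities are bounded together with their derivatives.

Let $A_k(\mathbf z)$ be the local norm (A.3) of $\phi$, with $\beta=1-\kappa$. It dominates $(\mathbb E\int_0^\tau\theta^\beta\Theta_k(\mathbf z)^2ds)^{1/2}$, where $\theta=1+\tau-s$. In (5.2), the term $B=[k]$ carries the factor $\lambda$ and has the form allowed in Lemma A.2. The other terms involve fewer ghosts. For $\lambda_0$ small, that lemma gives
$$A_k\le C\,\Gamma_k*\Big(a_k\,(\mathcal T_\tau\Lambda^{2c}(\eta))^{1/2}+\sum_{\emptyset\ne B\subsetneq[k]}\mathbf 1_B(\mathbf z)\sum_{|\mathbf z'-\mathbf z_B|\le C}A_{|B|}(\mathbf z')\Big).$$

For both array norms, convolution with $\Gamma_k$ costs a factor $CR^\kappa$. The map $a\mapsto\mathbf 1_B(\mathbf z)a(\mathbf z_B)$ is bounded for both. Induction on $k$ therefore bounds $A_k$ by $(\mathcal T_\tau\Lambda^{2c}(\eta))^{1/2}$ times an array that is independent of $\eta$ and has norm at most $CR^{k\kappa}\max_j\|a_j\|$. By (A.3), we have $|\phi_0|_{r,\mathbf z}+R|\nabla\phi_0|_{r,\mathbf z}\le CR^\kappa A_k(\mathbf z)$, which completes the proof. $\square$

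Together with Lemma 8.1, this gives, for $\tau\le TL^2$,
$$\|\mathcal T_\tau W\|_{K,r,c}+(1+\tau)^{1/2}\|\nabla\mathcal T_\tau W\|_{K,r,c}\preceq\|W\|_{K,r+1,c}.\tag{5.3}$$

### 5.3. The iterative structure of the cumulants

**Lemma 5.3.** *Let $q=\sum_{y\in\eta}\nabla_yu\cdot\nabla_yu'$. Then*
$$\|q\|_{K,r,c+c'+1}\le C\,\|\nabla u\|_{K+1,r,c}\,\|\nabla u'\|_{K+1,r,c'}.\tag{5.4}$$

*Proof.* By (3.1), $q(\eta)=\sum_{y\in\eta}H(y,\eta-\delta_y)$ with $H(x,\cdot)=\nabla_xD_xu\cdot\nabla_xD_xu'$. Therefore
$$D^kq=\sum_{y\in\eta}D_{[k]}H(y,\eta-\delta_y)+\sum_{a\in[k]}D_{[k]\setminus\{a\}}H(x_a,\eta),$$
$$D_AH(x,\cdot)=\sum_{B\cup B'=A}\nabla_xD_xD_Bu\cdot\nabla_xD_xD_{B'}u'.$$
Each cube contains at most $\Lambda(\eta)$ particles, and $\Lambda(\eta-\delta_y)\le\Lambda(\eta)$. So it suffices to bound $\|\cdot\|_{\infty,1}$ for arrays of the form $a(z,\mathbf z_B)\,a'(z,\mathbf z_{B'})$, and for their sums over $z$.

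Suppose the index held fixed belongs to the first factor. Summing the second factor over the indices in $B'\setminus B$ gives at most $\|a'\|_{\infty,1}$. The remaining sum is at most $\|a\|_{\infty,1}$. The other case is symmetric. $\square$

Let $F_j(\eta)=\sum_{y\in\eta}f_j(y/L)$, and define
$$u_s(\eta;z)=\log\mathbb E\Big[\exp\Big(z\sum_{L^2t_j>s}F_j(\eta_{L^2t_j})\Big)\,\Big|\,\eta_s=\eta\Big],\qquad u_s^{(n)}=\partial_z^nu_s\big|_{z=0}.$$
For a fixed particle number, this is analytic near $z=0$. We have $\gamma_n=N^{-1}u_0^{(n)}(\eta_0)$. Between observation times, $(\partial_s+\mathcal L)u+\sum_y|\nabla_yu|^2=0$. Hence $u_s^{(1)}=\sum_{L^2t_j>s}\mathcal T_{L^2t_j-s}F_j$ and, for $n\ge2$,
$$u_s^{(n)}=\int_s^{TL^2}\mathcal T_{s'-s}\,q^{(n)}_{s'}\,ds',\qquad q^{(n)}=\sum_{k=1}^{n-1}\binom nk\sum_{y\in\eta}\nabla_yu^{(k)}\cdot\nabla_yu^{(n-k)}.\tag{5.5}$$
We set $q^{(1)}=0$.

**Proposition 5.4.** *For all fixed $n,K,r$,*
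$$\|u_s^{(n)}\|_{K,r,n-1}+L\|\nabla u_s^{(n)}\|_{K,r,n-1}+L^2\|q_s^{(n)}\|_{K,r,n-1}\preceq1.\tag{5.6}$$

*Proof.* We have $D^1F_j=f_j(\cdot/L)$ and $D^kF_j=0$ for $k\ge2$. So Lemma 5.1 gives $\|\mathcal LF_j\|_{K,r,0}\le CL^{-2}$. Now write $\mathcal T_\tau F_j=F_j+\int_0^\tau\mathcal T_s\mathcal LF_j\,ds$ and apply (5.3). This settles $n=1$.

Assume the claim for the lower orders, with indices $K+1$ and $r+1$. Then (5.4) bounds $q^{(n)}$ with indices $K$ and $r+1$. Insert this into (5.5), and use (5.3) together with $\int_0^{TL^2}(1+s)^{-1/2}ds\le CL$. $\square$

The next lemma says that, in mean square, $\nabla_yu^{(n)}$ does not oscillate on the microscopic scale.

**Lemma 5.5.** *Start the process at a time $s_0\le TL^2$ from a Poisson configuration with $\rho\le M+1$. Let $\phi_s=D^1u_s^{(n)}(\eta_s)$. With integrals over $[s_0,TL^2]$,*
$$\mathbb E\int\sum_z|\nabla^2\phi_s|^2_{r,z}\,ds\preceq NL^{-2},\qquad\mathbb E\int\sum_i|\nabla_{X_i}u_s^{(n)}-\nabla\phi_s(X_i)|^2ds\preceq NL^{-1/2}.$$

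*Proof.* Let $Z^i=\nabla_{X_i}D^1u^{(n)}$. Between observation times,
$$d\phi=-(\Delta\phi+\lambda S_1u^{(n)}+D^1q^{(n)})\,ds+\sqrt2\sum_iZ^i\cdot dB_i .$$
On each such interval, apply Itô's formula to $\|\nabla\phi\|^2_{H^r(\mathbb T_L)}$. The term $\lambda S_1$ is absorbed by (5.2). The endpoint terms and $D^1q^{(n)}$ are bounded by (5.6) and Lemma 8.1. We obtain
$$\mathbb E\int\Big(\|\nabla^2\phi\|_{H^r}^2+\sum_i\|\nabla Z^i\|_{H^r}^2\Big)ds\preceq NL^{-2}.$$
Itô's formula for $\|\phi\|_{L^2}^2$ then gives $\mathbb E\int\sum_i\|Z^i\|^2_{L^2}\,ds\preceq N$.

By symmetry, $\nabla_xu(\eta+\delta_x)=\nabla_{X_i}u(\eta+\delta_x)$ at $x=X_i$. This reads $\nabla\phi(X_i)=\nabla_{X_i}u^{(n)}+Z^i(X_i)$. To conclude, use
$$|Z^i(X_i)|^2\le C\ell^{-d}\|Z^i\|_{L^2}^2+C\ell^2\|\nabla Z^i\|_{H^r}^2$$
with $\ell=L^{1/2}$. $\square$

## 6. Proof of Theorem 2.1

The tensor $P$ is constructed in Proposition 7.3. Put
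$$\mathcal U_L^{(n)}(t,\rho)=N^{-1}\mathbb E_\rho u^{(n)}_{L^2t}.$$
We prove the following statement by induction on $n\le m+1$.

$(I_n)$ *The functional $U^{(n)}$ is well defined, and $|\mathcal U_L^{(n)}-U^{(n)}|\preceq L^{-\alpha_n}$ for some $\alpha_n=\alpha_n(d)\in(0,1)$. The bound is uniform for $t\le T$ and $\rho$ in any admissible set.*

The statement $(I_1)$ follows from Proposition 7.4. Assume $(I_1),\dots,(I_n)$. In Steps 1 and 2 we fix $k\le n$ and drop it from the notation.

**Step 1: The functional derivative.** Let
$$\varphi_L(t,x,\eta)=D_{Lx}u_{L^2t}(\eta),\qquad h_L(t,\rho)=\mathbb E_\rho\varphi_L(t,\cdot,\eta).$$
By (3.2), $h_L=\delta\mathcal U_L/\delta\rho$. By (5.6), $|\nabla h_L|\preceq1$, and the second derivative of $\mathcal U_L$ in a direction $\psi$ is $\preceq\|\psi\|_\infty^2$.

Take $\psi=\chi_\ell(\cdot-x)$, with $\ell=L^{-\epsilon}$ and $\epsilon=\alpha_k/(4d+12)$. For large $L$, the profiles $\rho+L^{-\alpha_k/2}\psi$ stay in an admissible set. Comparing difference quotients and using $(I_k)$, we find for $L\le L'\le2L$
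$$\|h_L-h_{L'}\|_\infty\preceq\ell+L^{-\alpha_k/2}\ell^{-2d}\le2L^{-\epsilon}.$$
So $h_L$ converges uniformly to a limit $h$, and $\|h_L-h\|_\infty\preceq L^{-\epsilon}$. Uniform convergence of the derivatives shows that $h=\delta U/\delta\rho$.

**Step 2: Strong convergence of gradients.** Start the process at time $t$ with profile $\rho$. Write $\rho_{t'}=\Phi_{t'-t}\rho$ and $\varphi_L(t')=\varphi_L(t',\cdot,\eta_{L^2t'})$.

For $\ell\in(0,1)$, consider $G(\eta)=(\chi_\ell*\varphi_L)(t',x,\eta)$. The case of two ghosts in (5.6) gives
$$|D_yG|+L|\nabla_yD_yG|\preceq N^{-1}\ell^{-d}\Lambda^{k-1}.$$
Compare $\eta_{L^2t'}$ with an independent Poisson configuration of profile $\rho_{t'}$, using Lemmas 7.1 and 7.2. Since $|\nabla\varphi_L|\preceq\Lambda^{k-1}$, we get
$$\|\varphi_L(t')-h(t',\rho_{t'})\|_\infty\preceq\Lambda^{k-1}\Big(\ell+\ell^{-d}\big(\|\mu_{t'}-\rho_{t'}\|_{BL}+L^{-1/4}\big)\Big)+L^{-\epsilon}.$$
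We have $\|\mu_{t'}-\rho_{t'}\|_{BL}\le C\Lambda$. Choose $\ell=L^{-\epsilon'}$ with $\epsilon'=\min\{\epsilon,\frac1{40(d+1)}\}$. Proposition 7.4 and Lemma 8.1 then yield, in the norm of $L^2(\Omega\times[t,T]\times\mathbb T)$,
$$\|\varphi_L-h\|\preceq L^{-\epsilon'}.$$

In the same norm, Lemma 5.5 gives $\|\nabla^2\varphi_L\|\preceq1$. Apply $\|\nabla g\|^2\le\|g\|\,\|\nabla^2g\|$ to $g=\mathbb E\varphi_L-\mathbb E\varphi_{L'}$ and to $g=\varphi_L-\mathbb E\varphi_L$. It follows that $\nabla h(\cdot,\rho_\cdot)$ is square integrable, uniformly on admissible sets, and that
$$\|\nabla\varphi_L-\nabla h\|\preceq L^{-\epsilon'/2}.\tag{6.1}$$
In particular, $U^{(n+1)}$ is well defined.

**Step 3: Closing the induction.** Let
$$w=\sum_{k=1}^n\binom{n+1}k\nabla\varphi_L^{(k)}\cdot\nabla\varphi_L^{(n+1-k)}.$$
By (5.6), $\mathbb E\int\sum_i|\nabla_{X_i}u^{(k)}|^2ds\preceq N$. So (5.5), Lemma 5.5 and the Cauchy–Schwarz inequality give
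$$\Big|\mathcal U_L^{(n+1)}(t,\rho)-\mathbb E\int_t^T\langle w,\mu_{t'}\rangle\,dt'\Big|\preceq L^{-1/4}.$$

Put $\omega=N^{-1}\sum_z\sup_{Q_z/L}|\nabla w|$. Mollifying $w$ at a scale $\ell$, we obtain
$$|\langle w,\mu_{t'}-\rho_{t'}\rangle|\le C\ell\Lambda\omega+C\ell^{-1}\|w\|_\infty\|\mu_{t'}-\rho_{t'}\|_{BL}.$$
By (5.6), $\|w\|_\infty\preceq\Lambda^n$. Lemmas 5.5 and 8.1 give $\mathbb E\int\Lambda\omega\,dt'\preceq1$. With $\ell=L^{-1/40}$, Proposition 7.4 lets us replace $\mu_{t'}$ by $\rho_{t'}$ at a cost $\preceq L^{-1/40}$.

Now (6.1) turns the resulting expression into (2.3), with a polynomial error. This proves $(I_{n+1})$, and with it part (i).

**Step 4: Deterministic initial data.** Use (5.6) and Lemma 7.1 with $\ell=L$ to compare $\eta_0$ with a Poisson configuration of profile $\rho_0$. By A4 and Lemma 7.2,
$$|\gamma_n-\mathcal U_L^{(n)}(0,\rho_0)|\preceq L^{-1/4}.$$
This proves (ii), also for $n=m+1$.

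**Step 5: The Edgeworth expansion.** Put $z=i\xi N^{-1/2}$, and let $\mathcal M_s=N(\mathbb E[\mathcal O\mid\mathcal F_s]-\mathbb E\mathcal O)$. Then $d\mathcal M=\sqrt2\sum_i\nabla_{X_i}u^{(1)}\cdot dB_i$. Define
$$a=z\mathcal M+\tfrac12z^2u^{(2)},\qquad v=\sum_{n=3}^{m+1}\frac{z^nu^{(n)}}{n!},\qquad\mathcal X=e^a\,\mathsf E_m(v).$$
Since $u^{(2)}$ is a variance, $|e^a|\le1$. At the final time, $\mathcal X=e^{i\xi Y}$.

In this step, $\nabla$ is the gradient in all particle positions, with $\nabla\mathcal M=\nabla u^{(1)}$. Writing $\mathcal A$ for the Itô drift, we have
$$e^{-a}\mathcal A\mathcal X=\mathsf E_m(v)\,(\mathcal Aa+\nabla a\cdot\nabla a)+\mathsf E_m'(v)\,(\mathcal Av+2\nabla a\cdot\nabla v)+\mathsf E_m''(v)\,\nabla v\cdot\nabla v .$$

We suppress powers of $\Lambda$ and of $1+|\xi|$. Building $\eta$ one particle at a time, (5.6) gives $|u^{(n)}|\preceq N$. It also gives $|\nabla u^{(k)}\cdot\nabla u^{(l)}|\preceq NL^{-2}$. Hence $|v|\preceq N^{-1/2}$, and replacing $\mathsf E_m'$ and $\mathsf E_m''$ by $\mathsf E_m$ costs $\preceq N^{-m/2}L^{-2}$.

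After this replacement, $\mathcal Au^{(n)}=-q^{(n)}$ cancels all powers of $z$ up to $z^{m+1}$ in the sum of the three coefficients. What remains is again $\preceq N^{-m/2}L^{-2}$. Integrating in time and using Lemma 8.1,
$$|\mathbb Ee^{i\xi Y}-\mathcal X_0|\preceq(1+|\xi|)^CN^{-m/2}.$$
By Step 4, $\gamma_2,\dots,\gamma_{m+1}$ are bounded. Dropping the term $n=m+1$ from $\mathcal X_0$ therefore costs $C(1+|\xi|)^CN^{-(m-1)/2}$. This proves (iii). $\square$

## 7. Quantitative convergence to the hydrodynamic limit

### 7.1. Two preliminary estimates

**Lemma 7.1.** *If $|D_xG|+\ell|\nabla_xD_xG|\le A\Lambda^c$, then*
$$|G(\eta)-G(\eta')|\le A\,(\Lambda(\eta)+\Lambda(\eta'))^c\,\|\eta-\eta'\|_\ell .$$

*Proof.* By Kantorovich duality, $\|\eta-\eta'\|_\ell$ is the least cost of turning $\eta$ into $\eta'$, when a displacement costs its length divided by $\ell$ and a creation or deletion costs one. As the masses are integers, some optimal plan does not split particles. Carry out this plan one particle at a time. The other particles always form a subconfiguration of $\eta+\eta'$. $\square$

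**Lemma 7.2.** *For $\rho\le M+1$, $\tau\le TL^2$ and $1\le\ell\le L$,*
$$\big(\mathbb E_\rho\|\eta_\tau-\mathbb E_\rho\eta_\tau\|_\ell^2\big)^{1/2}\preceq N\ell^{-1/4}.$$

*Proof.* Let $F=\eta(\chi_{\sqrt\ell}(\cdot-x))$. Its array $a_1$ satisfies $\sum_za_1(z)^2\le C\ell^{-d/2}$. We have
$$\operatorname{Var}F(\eta_\tau)=\operatorname{Var}_\rho(\mathcal T_\tau F)+2\,\mathbb E\int_0^\tau\sum_i|\nabla_{X_i}\mathcal T_{\tau-s}F|^2ds .$$
Use (3.2), Proposition 5.2 with $k=1$, Young's inequality and Lemma 8.1. They bound this variance by $\preceq\ell^{-d/2}$. The claim follows from
$$\|\nu\|_\ell\le C\ell^{-1/2}|\nu|(\mathbb T_L)+\int|\chi_{\sqrt\ell}*\nu|.\qquad\square$$

### 7.2. The pressure

Let $\eta^\vartheta$ be obtained from $\eta$ by keeping each particle independently with probability $\vartheta$. Define the stress of a particle at $x$, and its local average, by
$$\mathsf s(x,\eta)=\operatorname{sym}\int_0^1\mathbb E\sum_{y\in\eta^\vartheta}D_xb(y,\eta^\vartheta-\delta_y)\otimes(y-x)\,d\vartheta,\qquad W_z(\eta)=\sum_{x\in\eta}\chi(x-z)\,\mathsf s(x,\eta-\delta_x).$$
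By A1 and A3, $\mathsf s$ is bounded. Moreover $|D^kW_z|_{r,\mathbf z}\le C\Lambda$, and this norm vanishes unless all ghosts are within a bounded distance of $z$.

Consider $V(\eta)=\sum_yb(y,\eta-\delta_y)\cdot\nabla g(y/L)$ for a smooth function $g$. Differentiating $\mathbb EV(\eta^\vartheta)$ in $\vartheta$ gives
$$V(\eta)=\sum_{x\in\eta}\int_0^1\mathbb E\,D_xV\big((\eta-\delta_x)^\vartheta\big)\,d\vartheta .$$
By A2,
$$D_xV(\eta)=\sum_{y\in\eta}D_xb(y,\eta-\delta_y)\cdot\big(\nabla g(y/L)-\nabla g(x/L)\big).$$
Put $\widehat W_z=\eta(\chi(\cdot-z))\,I+\lambda W_z$. A Taylor expansion now yields
$$\frac d{dt}\mathbb E_\rho\langle g,\mu_t\rangle=\int_{\mathbb T}\nabla^2g:\sigma_t+O(L^{-1}\|\nabla^3g\|_\infty),\qquad\sigma_t(x)=\mathbb E_\rho\widehat W_{Lx}(\eta_{L^2t}).\tag{7.1}$$

For a constant $\rho\in[0,M+1]$, let $p_{L,\tau}(\rho)=\mathbb E_\rho W_0(\eta_\tau)$.

**Proposition 7.3.** *There is a function $p$, bounded in $C^{m+5}([0,M+1])$ uniformly in small $\lambda$, such that*
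$$|p_{L,\tau}-p|\preceq L^{-1/8}\qquad\text{for }L\le\tau\le TL^2.$$
*For small $\lambda$, the tensor $P(\rho)=\rho I+\lambda p(\rho)$ satisfies $\frac12I\le P'\le2I$.*

*Proof.* We may assume $T\ge1$.

**Step 1: Dependence on time.** Let $\Sigma=\int W_z\,dz$, so that $\|\Sigma\|_{K,r,1}\le C$. By translation invariance, $\mathbb E_\rho\eta_s=\rho\,dx$ and
$$p_{L,\tau}-p_{L,L}=N^{-1}\mathbb E_\rho\big[\mathcal T_L\Sigma(\eta_{\tau-L})-\mathcal T_L\Sigma(\eta_0)\big].$$
Apply (5.3), followed by Lemmas 7.1 and 7.2 with $\ell=L^{1/2}$ and by Lemma 8.1. The difference is $\preceq L^{-1/8}$.

**Step 2: Dependence on the volume.** Let $u_s=\mathcal T_sW_0$ on $\mathbb T_L$, for $s\le2L$. For $|x|\ge L/10$, Proposition 5.2 gives
$$|D_xu_s|+|\nabla_xD_xu_s|\le C(1+|\eta|)\,e^{-c\sqrt L},$$
where $|\eta|$ is the number of particles.

Take a smooth cutoff $0\le\zeta\le1$ that equals one on $B_{L/8}$ and is supported in $B_{L/4}$. Let $\eta$ be a configuration on $\mathbb T_{L'}$, with $L\le L'\le2L$. Keep each particle $y$ independently with probability $\zeta(y)$, and let $\tilde u_s(\eta)$ be the mean of $u_s$ at the resulting configuration.

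Apply $\partial_s-\mathcal L'$ to $\tilde u_s$, where $\mathcal L'$ is the generator on $\mathbb T_{L'}$. Two kinds of terms remain: those with a derivative on $\zeta$, and those in which the thinning changes a force. Each is a bounded multiple of $D_yu_s$ or $\nabla_yD_yu_s$ at a particle with $|y|\ge L/8-1$. Since $\tilde u_0=W_0$, Duhamel's formula gives
$$|\mathcal T'_{2L}W_0-\tilde u_{2L}|\le CL(1+|\eta|)^2e^{-c\sqrt L}.$$
The Poisson mean of $\tilde u_{2L}$ does not depend on $L'$. So $p_{L,2L}-p_{L',2L}$ is superpolynomially small. With Step 1, this gives the limit $p$ and the stated rate.

**Step 3: Regularity.** By (3.2) and (5.3),
$$\partial_\rho^kp_{L,L}=N^{-1}\int\mathbb E_\rho D^k\mathcal T_L\Sigma\,d\mathbf x\quad\text{is}\quad\preceq1\qquad(k\le m+6).$$
Interpolating with Steps 1 and 2 gives $\|p_{2L,2L}-p_{L,L}\|_{C^{m+5}}\preceq L^{-1/(8m+48)}$. Sum this over dyadic $L$. The constants are uniform in small $\lambda$, so the bounds on $P'$ follow after decreasing $\lambda_0$. $\square$

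The convergence is uniform in $\lambda$, and Poisson laws are invariant when $\lambda=0$. Hence $p(\rho)\to\mathbb E_\rho W_0$ as $\lambda\to0$. In Example 3.1(a) with pair force $-\nabla V$, this limit is $\frac12\rho^2(\int V)\,I+O(\rho^3)$. So $P$ is in general nonlinear.

### 7.3. The hydrodynamic limit

**Proposition 7.4.** *Uniformly for $t\le T$ and $\rho$ in an admissible set,*
$$\big(\mathbb E_\rho\|\mu_t-\Phi_t\rho\|_{BL}^2\big)^{1/2}\preceq L^{-1/20}.$$

*Proof.* By Lemma 7.2, it suffices to estimate $\mathbb E_\rho\mu_t-\Phi_t\rho$.

**Step 1: Short times.** Let $t\le t_*=L^{-1/5}$ and $G=\mathcal T_{L^2t}\widehat W_0$. By translation invariance, $\sigma_t(x)=\mathbb E_{\rho(x+\cdot)}G$. Differentiate twice in $x$ using (3.2). The $\|\cdot\|_1$ bounds of Proposition 5.2 give $\|\sigma_t\|_{C^2}\preceq1$.

Next, interpolate linearly between the profile $\rho(x+\cdot)$ and the constant $\rho(x)$. Using (3.2) and $\sum_z|z|\,\Gamma_1(z)\le CR^{1+\kappa}$, we get
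$$|\sigma_t(x)-\mathbb E_{\rho(x)}G|\preceq R/L\le CL^{-1/10}.$$
For $t\ge1/L$, Proposition 7.3 then gives $\|\sigma_t-P(\rho)\|_\infty\preceq L^{-1/10}$. Interpolation with the $C^2$ bound gives
$$\|\nabla(\sigma_t-P(\rho))\|_\infty\preceq L^{-1/20}.$$
For $t<1/L$, this gradient is $\preceq1$. Also $\|\nabla(P(\Phi_t\rho)-P(\rho))\|_\infty\le Ct$.

Given $g$ with $|g|,|\nabla g|\le1$, mollify it at scale $L^{-1/4}$ and insert it into (7.1). Integrate by parts once and compare with (2.1). We obtain
$$\|\mathbb E_\rho\mu_t-\Phi_t\rho\|_{BL}\preceq L^{-1/4}+t_*L^{-1/20}+t_*^2+L^{-1/2}\le CL^{-1/4}.\tag{7.2}$$

**Step 2: All times.** For $t>t_*$, split $[0,t]$ into $l$ equal steps of length $\bar t\in[t_*/2,t_*]$. Let $g$ be as above, now mollified at scale $1/L$. Put $\rho_j=\Phi_{j\bar t}\rho$ and
$$G_j=N^{-1}\mathcal T_{L^2(t-j\bar t)}\big[\eta(g(\cdot/L))\big].$$
Then
$$\langle g,\mathbb E_\rho\mu_t-\Phi_t\rho\rangle=\sum_{j=1}^l\big(\mathbb E_{\rho_{j-1}}G_j(\eta_{L^2\bar t})-\mathbb E_{\rho_j}G_j(\eta_0)\big).$$
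By (5.3), $|D_xG_j|+L|\nabla_xD_xG_j|\preceq N^{-1}(t-j\bar t)^{-1/2}$ for $j<l$. For $j=l$, this quantity is at most $2N^{-1}$. Lemmas 7.1 and 7.2, together with (7.2), bound the sum by
$$\preceq L^{-1/4}\Big(1+\sum_{j<l}(t-j\bar t)^{-1/2}\Big)\le CL^{-1/4}/t_*=CL^{-1/20}.\qquad\square$$

## 8. Moment bounds for the local particle number

**Lemma 8.1.** *For every $q\ge1$ and $\tau\le TL^2$, we have $(\mathcal T_\tau\Lambda^q)^{1/q}\preceq\Lambda$. In particular, $\mathbb E_\rho\Lambda(\eta_\tau)^q\preceq1$ for $\rho\le M+1$.*

*Proof.* Let $F_z=\eta(\zeta(\cdot-z))$, where $\zeta\ge\mathbf 1_{Q_0}$ is a fixed smooth bump function. Proposition 5.2 with $k=1$ and $c=0$ gives, for $s\le\tau$,
$$|D_x\mathcal T_sF_z|+(1+s)^{1/2}|\nabla_xD_x\mathcal T_sF_z|\le CR^\kappa\,\Gamma_1(x-z).$$
Building $\eta$ one particle at a time, we get $\mathcal T_sF_z\le CR^{2\kappa}\Lambda$. By (3.1),
$$\sum_y|\nabla_y\mathcal T_sF_z|^2\le CR^{3\kappa}(1+s)^{-1}\Lambda .$$

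Let $\mathsf m=\sup_{s\le\tau}(\mathbb E_\eta\Lambda(\eta_s)^q)^{1/q}$, which is finite, and let $q\ge2$. The Burkholder–Davis–Gundy inequality for the martingale $s'\mapsto\mathcal T_{s-s'}F_z(\eta_{s'})$ yields
$$\|F_z(\eta_s)\|_{L^q}\le C_qR^{2\kappa}\big(\Lambda(\eta)+\mathsf m^{1/2}\big).$$
Taking the maximum over the $L^d$ cubes costs a factor $L^{d/q}$. Hence $\mathsf m\le C_qL^{2d/q}R^{4\kappa}\Lambda(\eta)$.

The threshold $\lambda_0$ does not depend on $q$. Take $\kappa$ small and $q$ large; smaller exponents follow from Jensen's inequality. The last claim holds because, under a Poisson law of bounded intensity, $\Lambda$ has moments $O((\log L)^q)$. $\square$

## Appendix A. Weighted estimates for the backward heat equation

We work on the torus of side $L$ in dimension $n=dk$. A weight $w$ is in $A_1$ if its average over each cube is at most $C$ times its infimum there. It is in $A_2$ if the product of the averages of $w$ and $1/w$ over cubes is bounded. It follows from these definitions that sums of $A_1$ weights with a common constant are in $A_1$, and that a quotient of two $A_1$ weights is in $A_2$.

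For $w\in A_2$ we use two classical results in their periodic form.

- The maximal operator is bounded on $L^2(w)$ [Mu].
- For a smooth dyadic Littlewood–Paley decomposition, with the mean counted as one block, $\|f\|_w^2\simeq\sum_j\|\pi_jf\|_w^2$ [Ku].

The constants depend only on $n$ and the $A_2$ constant. By scaling, they do not depend on $L$.

Let $\phi,S,Z=(Z^i)$ be adapted, and bounded together with their spatial derivatives. Suppose that
$$d\phi=-(\Delta\phi+S)\,ds+\sqrt2\sum_iZ^i\cdot dB_i\qquad\text{on }[0,\tau].\tag{A.1}$$
Fix $\beta\in(0,1)$. With $\theta=1+\tau-s$ and $R^2=1+\tau$, define pointwise in space
$$[\phi]^2=R^{2\beta}\Big(|\nabla\phi_0|^2+\frac{|\phi_0|^2}{R^2}\Big)+\int_0^\tau\theta^\beta\Big(|\nabla^2\phi|^2+\frac{|\nabla\phi|^2}\theta+\frac{|\phi|^2}{\theta^2}+|\nabla Z|^2+\frac{|Z|^2}\theta\Big)ds .$$

**Lemma A.1.** *For $w\in A_2$,*
$$\mathbb E\int[\phi]^2w\le C\,\mathbb E\int\Big(|\phi_\tau|^2+|\nabla\phi_\tau|^2+\int_0^\tau\theta^\beta|S|^2ds\Big)w .$$

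*Proof.* It suffices to treat one block. Let its frequencies be of size $\sqrt\nu$, with $\nu=0$ for the mean. On this block,
$$\|\nabla^lf\|_w\simeq\nu^{l/2}\|f\|_w,\qquad\|e^{s\Delta}f\|_w\le Ce^{-c\nu s}\|f\|_w,$$
because the convolutions involved are dominated by the maximal operator.

Let $y(\theta)$ and $g(\theta)$ be the $L^2(\Omega;L^2(w))$ norms of $\phi_s$ and $S_s$. By (A.1),
$$\phi_s=\mathbb E\Big[e^{(\tau-s)\Delta}\phi_\tau+\int_s^\tau e^{(s'-s)\Delta}S_{s'}\,ds'\,\Big|\,\mathcal F_s\Big].$$
Consequently,
$$y(\theta)\le Ce^{-c\nu(\theta-1)}y(1)+C\int_1^\theta e^{-c\nu(\theta-\theta')}g(\theta')\,d\theta'.$$
We claim that, with $\omega=\theta^\beta(\nu+1/\theta)$,
$$\sup_\theta\,\omega y^2+\int\omega\,(\nu+1/\theta)\,y^2\,d\theta\le C(1+\nu)\,y(1)^2+C\int\theta^\beta g^2\,d\theta.\tag{A.2}$$

The contribution of $y(1)$ is a direct computation, using $\beta<1$. For the contribution of $g$ to the integral, note that
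$$(\nu+1/\theta)\,e^{-c\nu(\theta-\theta')}\le C/\theta+\nu e^{-c\nu(\theta-\theta')}\mathbf 1_{\theta'>\theta/2}.$$
The first term is handled by Hardy's inequality, valid for $\beta<1$, and the second by Young's inequality. For the supremum, use Cauchy–Schwarz and $\int_0^\theta e^{-2c\nu(\theta-\theta')}\theta'^{-\beta}d\theta'\le C/\omega$.

Finally, $|\omega'|\le\omega/\theta$. So Itô's formula for $\omega\|\phi\|_w^2$ gives
$$\mathbb E\int\omega\|Z\|_w^2\,ds\le(1+\nu)\,y(1)^2+C\int\omega\big((\nu+1/\theta)y^2+yg\big)\,d\theta .$$
This is controlled by (A.2), and the lemma follows by summing over the blocks. $\square$

With the sum running over the derivatives that occur in $|\cdot|_{r,\mathbf z}$, put
$$A(\mathbf z)^2=\mathbb E\sum_{\partial}\int_{Q_{\mathbf z}}[\partial\phi]^2 .\tag{A.3}$$

**Lemma A.2.** *Let $\kappa\in(0,1)$ and $C_0\ge1$. There are $\delta,C>0$, independent of $L$ and $\tau$, with the following property. If an array $a$ satisfies*
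$$\big(\mathbb E|\phi_\tau|^2_{r+1,\mathbf z}\big)^{1/2}\le a(\mathbf z),\qquad\Big(\mathbb E\int_0^\tau\theta^\beta|S|^2_{r,\mathbf z}\,ds\Big)^{1/2}\le a(\mathbf z)+\delta\sum_{|\mathbf z'-\mathbf z|\le C_0}A(\mathbf z'),$$
*then $A\le C\,\Gamma_k*a$.*

*Proof.* We may assume $a>0$. Fix $\mathbf z_0$. Let $\mathsf d$ be the distance to $\mathbf z_0$, mollified at scale $R$, and put $e=\exp(-\delta\,\mathsf d/R)$. Then
$$|\nabla e|\le C\delta e/R,\qquad|\nabla^2e|\le C\delta e/R^2,\qquad e\simeq e^{-\delta|\cdot-\mathbf z_0|/R}.$$

For $\psi=\partial\phi$, the product $e\psi$ solves (A.1) with source $e\,\partial S-2\nabla e\cdot\nabla\psi-\psi\Delta e$. Since $\theta\le R^2$, we have $[e\psi]\simeq e[\psi]$. The two new source terms are bounded by $C\delta e[\psi]$ in $L^2(\theta^\beta ds)$.

The weight $\varpi=(1+|\cdot|)^{-n+\kappa}$ is in $A_1$, uniformly in $L$. Hence so is
$$v=\sum_{\mathbf z}\varpi(\cdot-\mathbf z)\,e(\mathbf z)\,a(\mathbf z).$$
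Therefore $w=\varpi(\cdot-\mathbf z_0)/v$ is in $A_2$, with a constant depending only on $n$ and $\kappa$. Both $w$ and $e$ change by bounded factors over bounded distances. So Lemma A.1 gives
$$\sum A^2e^2w\le C\delta^2\sum A^2e^2w+C\sum a^2e^2w .$$
Fix $\delta$ so that the first term on the right is absorbed.

Since $ea\le v$ on the lattice,
$$\sum a^2e^2w\le\sum_{\mathbf z}e(\mathbf z)\,a(\mathbf z)\,\varpi(\mathbf z-\mathbf z_0)=v(\mathbf z_0).$$
On the left, keep only the term $\mathbf z_0$, where $w=1/v(\mathbf z_0)$. This gives $A(\mathbf z_0)\le Cv(\mathbf z_0)\le C(\Gamma_k*a)(\mathbf z_0)$. $\square$

## Appendix B. Forces satisfying the assumptions

**Pair forces with a cutoff.** Choose the following data:

- an odd function $\mathsf k\in C_c^\infty(B_{1/4};\mathbb R^d)$;
- $\zeta\in C_c^\infty(B_{1/8})$ with $\int\zeta=1$;
- $\psi\in C_c^\infty(B_{1/2})$ with $\mathbf 1_{B_{1/4}}\le\psi\le1$;
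- $\vartheta\in C_c^\infty(\mathbb R)$ with $\vartheta=1$ on $[0,n_0]$.

Set
$$b(x,\eta)=\sum_{y\in\eta}\mathsf k(x-y)\int\zeta\Big(w-\frac{x+y}2\Big)\,\vartheta\big(\psi*(\eta+\delta_x)(w)\big)\,dw .$$
This equals $\sum_y\mathsf k(x-y)$ whenever fewer than $n_0$ other particles are within distance one of $x$. Assumptions A1 and A2 are clear.

For a given $w$, every contributing pair lies in $B_{1/4}(w)$. The factor $\vartheta$ and its derivatives vanish unless that ball holds a bounded number of particles, with or without ghosts. So only boundedly many pairs contribute at each $w$, which gives A3.

**The Widom–Rowlinson fluid.** Let $\psi\in C_c^\infty(B_{1/2};[0,1])$ be radial, nonincreasing, and constant on some ball $B_{r_0}$. Set
$$H(\eta)=\int\Big(1-\prod_{y\in\eta}\big(1-\psi(w-y)\big)\Big)dw,\qquad b(x,\eta)=-\nabla_xH(\eta+\delta_x).$$
Assumptions A1 and A2 follow from locality and translation invariance. Each ghost contributes a factor $-\psi(w-x_a)$ under the integral, so the first term in A3 is bounded. For the second term, it suffices to bound
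$$\int_{B_{1/2}(x_1)}\sum_{y\in\eta}|\nabla\psi(w-y)|\prod_{y'\ne y}\big(1-\psi(w-y')\big)\,dw .$$

Place at each particle a ball with an independent random radius, which exceeds $|w|$ with probability $\psi(w)$. The integral is the mean area, inside $B_{1/2}(x_1)$, of the boundary of the union of these balls. Only centres in $B_1(x_1)$ matter, and every nonzero radius is at least $r_0$.

By the triangle inequality, the cones from the centres to the exposed parts of their spheres have disjoint interiors. The area is therefore at most $d/r_0$ times the volume of the union, which is bounded. This proves A3.
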